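\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{crit}{Criterion}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tM}{\widetilde M}
\newcommand{\eps}{\varepsilon}

\title[A convex cocompact 3-manifold group]{A convex cocompact closed hyperbolic 3-manifold group in a mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F65, 57K20; Secondary 20F67, 57K32}
\keywords{convex cocompactness, pseudo-Anosov map, surface bundle, branched cover.}

\begin{document}

\begin{abstract}
We prove that the fundamental group of some closed hyperbolic $3$-manifold is a convex cocompact subgroup of the mapping class group of a closed surface. In particular all its non-trivial elements are pseudo-Anosov.

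The manifold fibers over the circle, and its fiber group is a doubly degenerate surface subgroup of the mapping class group. The corresponding surface bundle over a surface is atoroidal, but its fundamental group is not hyperbolic.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results and history}
Let $S$ be a closed orientable surface of genus at least two. A finitely generated subgroup $K$ of the mapping class group $\Mod(S)$ is \emph{convex cocompact} if its orbits in the Teichm\"uller space are quasiconvex \cite{FM02}. It is \emph{purely pseudo-Anosov} if all its elements of infinite order are pseudo-Anosov.

For subgroups of hyperbolic and relatively hyperbolic groups, quasiconvexity has equivalent geometric and dynamical descriptions, due to Bowditch \cite{Bo99} and to Gerasimov and Potyagailo \cite{GP11}. The same is true in $\Mod(S)$ \cite{KL08a}, \cite{KL08b}. Moreover $K$ is convex cocompact if and only if the associated extension of $K$ by $\pi_1S$ is hyperbolic \cite{FM02}, \cite{Ha05}, \cite{MS12}. We will use the following theorem of Bestvina, Bromberg, Kent and Leininger.

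\begin{crit}[\cite{BBKL20}]
A subgroup of $\Mod(S)$ is convex cocompact if and only if it is finitely generated, undistorted and purely pseudo-Anosov.
\end{crit}

The theory has been short of examples. On the Kleinian side the basic ones are the groups of closed hyperbolic $3$-manifolds. Their fiber subgroups, and degenerate surface groups in general, mark the limits of the criteria for quasiconvexity; see the examples and questions in \cite[Section 9]{GP11}. For $\Mod(S)$ even the existence of a purely pseudo-Anosov closed surface group, which Potyagailo asked about in the 1990s (see \cite{GH99} and \cite[1.1]{KL24}), was established only recently, by Kent and Leininger \cite{KL24}. They represented the figure-eight knot group in a mapping class group so that exactly the non-peripheral elements become pseudo-Anosov. The resulting surface groups are counted in \cite{HRW26}.

Kent and Leininger ask which hyperbolic $n$-manifold groups have such type-preserving representations; a variant of this question is due to Reid \cite[Question 4.10]{Re06}. For a closed manifold this asks for a purely pseudo-Anosov embedding. Leininger and Schleimer \cite{LS14} embedded every $\mathbb H^n$ quasi-isometrically in a curve graph, but not equivariantly. We know of no earlier purely pseudo-Anosov subgroup of cohomological dimension greater than two. Our main result is the following.

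\begin{thmA}
There exist a closed hyperbolic $3$-manifold $M$ fibering over the circle, a closed surface $S$, and an injective homomorphism $\pi_1M\to\Mod(S)$ with convex cocompact image.
\end{thmA}

The fiber of $M$ gives the counterpart of a doubly degenerate Kleinian group. Farb and Mosher asked whether finitely generated purely pseudo-Anosov groups are convex cocompact (see \cite[Question 1.1]{BBKL20}). This fails even for closed surface groups.

\begin{thmB}
Let $M$ and $S$ be as in Theorem A, and let $B$ be the fiber of $M$.
\begin{itemize}
\item[$\mathsf a$:] The associated $S$-bundle over $M$ is a closed aspherical $5$-manifold with hyperbolic fundamental group. It fibers over the circle.
\item[$\mathsf b$:] The closed surface group $\pi_1B<\Mod(S)$ is purely pseudo-Anosov, has infinite index in its normalizer, and is not convex cocompact. Its limit set in Thurston's boundary is a $2$-sphere.
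\item[$\mathsf c$:] The fundamental group of the $S$-bundle over $B$ is not hyperbolic, although it embeds in a hyperbolic group and so contains no Baumslag--Solitar group.
\end{itemize}
\end{thmB}

The starting point of the proof is not ours. Wright observed that a fixed-point-free map $f$ of a surface $\Sigma$, such that every curve fills together with its image, would give a purely pseudo-Anosov surface group through the configurations $\{x,f(x)\}$. Kent and Leininger observed that this representation extends to the mapping torus. Both ideas, and a related suggestion of Thurston on multisections of $\Sigma\times\Sigma$, are described in \cite{KL24}. We do not produce such a map. Instead we use five maps, and we allow their graphs to meet with local index $-3$. In a branched cover of order $3$, of the kind used by Atiyah \cite{At69} and Kodaira \cite{Ko67}, such intersections do no harm. We branch along the five graphs one after another, each time over a random set of lifts.

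\subsection{The structure of the paper}
In Section 2 we describe five affine maps of a surface of genus three and prove that the five images of any essential curve fill. In Section 3 we construct the tower of branched covers. In Section 4 we study how closed geodesics of the fiber move, and prove a convexity property of their lengths. Theorem A is proved in Section 5. Section 6 contains the proof of Theorem B and some questions.

\section{Five maps of the quaternion surface}

\subsection{Notations and definitions}
Let $D=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$ be the quaternion group. Take unit squares $[s]$, $s\in D$, and glue $[s\qi]$ to the right of $[s]$ and $[s\qj]$ above it. The result is a translation surface $\Sigma$ of genus three with four \emph{vertices} of angle $4\pi$. It was introduced in \cite{Fo06} and \cite{HS08}, and the action of its affine group on homology is described in \cite{MY10}.

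The group $D$ acts on $\Sigma$ by left multiplication, and $\Sigma/\{\pm1\}=\R^2/2\Z^2$. The elements other than $\pm1$ have no fixed points. The kernel of $\Z*\Z\to D$ is characteristic, so every matrix in $GL_2(\Z)$ is the derivative of an affine homeomorphism normalizing $D$. Thus any rational direction may be regarded as horizontal.

An \emph{edge} is a saddle connection; its holonomy is a primitive vector. The horizontal edges form two graphs, the \emph{spines}. Their complement consists of two cylinders of circumference $4$ and height $1$, whose middle curves are the \emph{cores}. The cores cut $\Sigma$ into two tori with two holes, one around each spine. The element $\qi$ preserves each cylinder and each spine, and it turns the cylinders by a quarter.

An essential closed curve is homotopic either to a multiple of a core or to a unique chain of edges making angles at least $\pi$ on both sides. We use these geodesic representatives, and write $\iota$ for the geometric intersection number. A geodesic is \emph{straight} if its tangent vector is constant. If a geodesic makes unequal angles at a vertex, the side of the smaller one is its \emph{narrow side} there.

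Let $F\subset D$ contain exactly one element of each pair $\pm s$. Then each vertex is sent to each vertex by exactly one element of $F$. Each cylinder or spine is sent to each parallel one by exactly two elements of $F$, and these differ by a quarter turn.

\subsection{The maps}
Let $o$ be the lower left vertex of $[1]$. Let $f$ be the affine homeomorphism with derivative $A=\left(\begin{smallmatrix}5&3\\3&2\end{smallmatrix}\right)$ which fixes $o$ and preserves each separatrix at $o$ in the eigendirections. Put
$$F=\{1,-\qi,-\qj,-\qk\},\qquad Q=F\cup\{f\}.$$

\begin{prop}\label{maps}
{\rm(a)} The map $f^3$ commutes with $D$. For $q\in F$ the map $q^{-1}f$ is conjugate to $f$ by an element of $D$.

{\rm(b)} The only fixed point of $f$ is $o$, and its index is $-3$.

{\rm(c)} On the $(-1)$-eigenspace $H^-\subset H_1(\Sigma;\R)$ of the element $-1\in D$ we have $\sum_{q\in F}q+2f=0$ and $\sum_{q\in F}q^{-1}+2f^{-1}=0$.
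\end{prop}

\begin{proof}
(a) The images under $f$ of the bottom and left sides of $[1]$ pass through the squares
$$1,\qi,\qk,\qj,-\qk,\qi,-1\qquad\text{and}\qquad 1,\qi,\qk,\qj .$$
The element $\qi$ takes the bottom side to its continuation with angle $\pi$ on the left. The element $\qj$ takes the left side to its continuation with angle $\pi$ on the right. The same continuations of the images begin in $[-\qj\qi]=[\qk]$ and $[\qj\qi\qj]=[\qi]$. So conjugation by $f$ acts as $\qi\mapsto\qk\mapsto\qj\mapsto\qi$, and $F=\{fsf^{-1}s^{-1}:s\in D\}$.

(b) The non-zero fixed points of $A$ on $\R^2/2\Z^2$ are $\pm(\frac25,\frac45)$ and $\pm(\frac45,-\frac25)$. Follow segments from $o$. The point $(\frac25,\frac45)\in[1]$ goes to $(\frac{22}5,\frac{14}5)\in[\qi\qj\qi\qi\qj\qi]=[-1]$. The point $(\frac45,-\frac25)\in[-\qj]$ goes to $(\frac{14}5,\frac85)\in[\qi\qj\qi]=[\qj]$. So $f$ exchanges the two lifts of each of these points. The other two points follow by a half-turn about $o$, which commutes with $f$. A singularity with four fixed prongs has index $1-4$.

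(c) Since $-1$ fixes the vertices, we may compute $H^-$ relative to them. Let $e_s,e'_s\in H^-$ be the projections of the bottom and left sides of $[s]$. The relation $e_1+e'_{\qi}=e'_1+e_{\qj}$ identifies $H^-$ with the quaternions, with $e_s=s$ and $e'_s=\frac12s(1+\qi-\qj-\qk)$. The first list above gives
$$fe_1=e_1+e'_{\qi}+e_{\qk}+e_{\qj}+e'_{-\qk}+e_{\qi}+e_{-1}+e'_{-\qi}=\tfrac12(-1+\qi+\qj+\qk)=:\rho .$$
Conjugations by $\rho$ and by $f$ agree on $D$. Hence $f$ acts as the left multiplication by the unit quaternion $\rho=-\frac12\sum_{q\in F}q$.
\end{proof}

\subsection{Filling}

\begin{prop}\label{straight}
Let $\gamma,c$ be closed geodesics with $\iota(q\gamma,c)=0$ for all $q\in F$. Then one of them is straight.
\end{prop}

\begin{proof}
We use only that $F$ contains one element of each pair $\pm s$. So we may exchange the curves and change coordinates. Suppose that neither curve is straight.

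Let $h$ be a linear form with irrational kernel. A vertex has two $h$-descending and two $h$-ascending sectors, which alternate. A geodesic joins the two descending sectors at a local maximum of $h$, and the two ascending ones at a local minimum. If neither curve is $h$-monotone, some $q\in F$ takes a maximum of $\gamma$ to a minimum of $c$, and the curves cross. So for every such $h$ one of the curves is monotone. It follows that the edges of each curve point into an open half-plane, and that their directions span two non-degenerate intervals of the projective line with disjoint interiors.

\emph{Case 1: the intervals have a common endpoint.} Make this direction horizontal and orient both curves so that their other edges go up. We may assume that $c$ runs along spines to the east and $\gamma$ to the west. At the first vertex of a maximal horizontal run the narrow side is the upper one, and at the last vertex it is the lower one. Choose a run on each curve. Let $m$ for $c$, and $m'$ for $\gamma$, be the number of edges of the run before the first vertex with lower narrow side. By symmetry assume $m\le m'$.

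Let $q\in F$ take that vertex of $\gamma$ to the first vertex $p$ of the run of $c$. Measure angles at $p$ counterclockwise from the outgoing edge of $c$. The incoming edge of $c$ has angle in $(\pi,2\pi)$. The incoming edge of $q\gamma$ has angle $2\pi$ or $0$. In the first case its outgoing edge has angle in $(0,\pi]$, and the curves cross at $p$. In the second case its outgoing edge has angle in $(2\pi,3\pi]$, and the curves share the $m$ edges to the east of $p$. Then $c$ is the upper curve at the west end of this segment and the lower one at the east end. Again they cross.

\emph{Case 2: the intervals are disjoint.} Let them be $[d_1,d_2]$ and $[d_3,d_4]$ in counterclockwise order, the $d_n$ being primitive vectors. Edges of the Farey graph do not cross. So after a reflection we may assume $|\det(d_1,d_3)|\ge2$. A maximal run of $\gamma$ in the direction $d_1$ contains an edge $e$ whose narrow side is the left one at its start and the right one at its end. This property does not depend on the orientation. Similarly $c$ has such an edge $e'$ in the direction $d_3$.

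Suppose that $qe$ and $e'$ leave a common vertex at an angle $\theta<\pi$, say at the angles $0$ and $\theta$. The adjacent edges of $q\gamma$ and $c$ have angles $\pi+\varphi$ and $\theta+\pi+\varphi'$, where $0\le\varphi'<\pi$, and $0\le\varphi<\theta$ because the intervals are disjoint. So the curves cross at this vertex.

Some Farey edge separates $d_1$ from $d_3$. Thus we may assume that $e=(a,b)$ and $e'=(-a',b')$ with $a,b,a',b'>0$. After a rotation by $\pi/2$, if necessary, either $a/b+a'/b'>2$ or all four numbers equal $1$. Two elements of $F$ take the horizontal cylinder in which $e$ begins to that in which $e'$ begins. One of them puts the start of $e$ at distance $0$, $1$ or $2$ to the left of the start of $e'$. Then the two edges either cross at a regular point or have a common endpoint at an angle less than $\pi$. This is a contradiction.
\end{proof}

\begin{prop}\label{fill}
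Let $\gamma$ and $c$ be essential simple closed curves.

{\rm(a)} If $q'\in F$ and $\iota(q\gamma,q'\gamma)=0$ for all $q\in F$, then $\gamma$ is a core.

{\rm(b)} There exists $q\in Q$ such that $\iota(q\gamma,c)>0$.
\end{prop}

\begin{proof}
Suppose first that $\gamma$ is straight and is not a core. It lies in a two-holed torus, and it does not separate it since its holonomy is non-zero. The quarter turn acts on the capped torus with order $4$ and with fixed points, so it acts on its homology as a rotation by $\pi/2$. Hence $\gamma$ has non-zero algebraic intersection with its image. Together with \ref{straight} this proves (a).

Suppose that (b) fails. By \ref{straight} we may assume that $\gamma$ is straight; if only $c$ is straight, the argument below applies to $F^{-1}$ and $f^{-1}$. Let $d=(x,y)$ be the primitive direction of $\gamma$, which we regard as horizontal. The number
$$\Delta=|\det(d,Ad)|=3|x^2-xy-y^2|$$
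is an odd multiple of $3$.

If $\gamma$ is a core, then $F\gamma$ contains both horizontal cores, so $c$ is horizontal. A horizontal edge crosses $\Delta\ge3$ consecutive cylinders of direction $Ad$. Hence $c$ crosses the core $f\gamma$.

So $\gamma$ is not a core. Let $N_1,N_2$ be the two-holed tori around the spines. By the first paragraph the subsurface filled by $F\gamma$ contains one-holed tori $Y_1\subset N_1$ and $Y_2\subset N_2$. Push $f\gamma$ off the vertices to its narrow sides. It always goes up, and each of its \emph{passages} through $N_1$ is the arc dual to one of the four edges of the spine. Since $N_1\setminus Y_1$ is a pair of pants, at most one of these four arcs can be homotoped off $Y_1$.

We claim that fewer than $2/3$ of the passages cross a given edge. In $\R^2/2\Z^2$ the spine becomes a circle of length $2$. The image of $f\gamma$ meets it in $\Delta$ equally spaced points, one of which is a vertex. So the proportion is at most $(\Delta+1)/2\Delta$, which suffices for $\Delta>3$. Let $\Delta=3$, and suppose that two consecutive passages cross the same edge. Then one is at an endpoint of an edge of $f\gamma$, and the other is inside that edge. Normalize it to be the edge $(1,3)$ starting in $[1]$. The first passage crosses the bottom of $[1]$ or of $[-\qi]$, while the second crosses the bottom of $[-1]$. So the proportion is at most $1/2$, and the claim holds.

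Put all curves in minimal position. More than a third of the passages through $N_1$ meet $Y_1$, and the same holds for $N_2$. In particular $Q\gamma$ fills a connected subsurface. If $c$ separates, this subsurface lies on one side of it, and we replace $c$ by a non-separating curve on the other side.

By \ref{maps}(c) the class $\sum_{q\in F}q\gamma+2f\gamma$ comes from the torus, and its holonomy is a non-zero multiple of $(A+2)d$. Its intersection with $c$ is zero, so the holonomy of $c$ is parallel to $(A+2)d$. Since $A+2\equiv1\pmod3$, the algebraic intersection of $c$ with a horizontal core is divisible by $3$.

The orthogonal complement of $H_1(Y_1)\oplus H_1(Y_2)$ in $H_1(\Sigma;\Z)$ is a unimodular plane. It contains the class of the core and the primitive class of $c$. The component in this plane of a loop disjoint from $c$ is a multiple of $c$. So such a loop also meets the core algebraically a multiple of three times. Apply this to an arc of $f\gamma$ from $Y_1$ to $Y_1$, closed up inside $Y_1$. Any two passages meeting $Y_1$ are thus a multiple of three passages apart. This is a contradiction.
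\end{proof}

\subsection{Counting crossings}
Let $P$ be the universal cover of $\Sigma$ and let $\Gamma=\pi_1\Sigma$. Let $G$ be the group of all lifts to $P$ of the elements of $\langle D,f\rangle$, and let $\tQ\subset G$ be the set of lifts of $Q$. The lifts of the four elements of $F$ have \emph{types} $1,\dots,4$, and the lifts of $f$ have type $5$.

Let $\lambda>2$ be the large eigenvalue of $A$. Choose linear forms $u,v$ with $u\circ A=\lambda u$ and $v\circ A=\lambda^{-1}v$. For a path $\alpha$ we put, \emph{at height} $\tau\in\R$,
$$u(\alpha)=e^{\tau}\int_\alpha|du|,\qquad v(\alpha)=e^{-\tau}\int_\alpha|dv|,\qquad|\alpha|=u(\alpha)+v(\alpha).$$
The leaves of $du=0$ and of $dv=0$ form $\R$-trees $T_u$ and $T_v$, on which $\Gamma$ acts freely. A path in $P$ is a geodesic for the length $|\cdot|$ if and only if it is monotone in both trees. Flat geodesics have this property. The map $f^3$ commutes with $Q$ and shifts the height. So all estimates below, including the hyperbolicity of $P$, are uniform in $\tau$.

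Two curves or paths $\alpha,\sigma$ are \emph{$\eta$-transverse} if $u(\alpha)v(\sigma)+v(\alpha)u(\sigma)\ge\eta|\alpha||\sigma|$.

\begin{prop}\label{count}
For every $\eta>0$ there exists $\eps>0$ with the following properties.

{\rm(a)} For $\eta$-transverse closed geodesics, $\sum_{q\in Q}\iota(q\gamma,c)\ge2\eps|\gamma||c|$.

{\rm(b)} Let $r$ be a large constant, and let $\alpha,\sigma\subset P$ be $\eta$-transverse geodesic segments, sufficiently long in terms of $r$. Then for at least $\eps|\alpha||\sigma|$ elements $g\in\tQ$ the segments $g\alpha$ and $\sigma$ have intersection number $\pm1$, and the endpoints of each are more than $r$ away from the other.
\end{prop}

\begin{proof}
(a) The space of projective geodesic currents is compact, and $\iota,u,v$ are continuous on currents \cite{Bo86}. So it suffices to show that non-zero currents $\nu,\nu'$ with $\iota(q\nu,\nu')=0$ for all $q\in Q$ are multiples of the same invariant lamination of $f$.

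If a non-zero current has zero intersection with another non-zero current, then it has zero intersection with a minimal measured lamination. Indeed, the boundaries of the convex hulls of the components of its lifted support give a lamination which it does not cross. Applying this twice we obtain minimal measured laminations $\mu,\mu'$ with $\iota(q\nu,\mu')=0=\iota(q\mu,\mu')$ for all $q\in Q$.

Suppose that $\mu'$ does not fill. Let $c$ be its support if this is a curve, and a boundary curve of the subsurface filled by $\mu'$ otherwise. Then $\iota(q\mu,c)=0$ for all $q$. So $\mu$ does not fill either, and it can be replaced by a curve in the same way. This contradicts \ref{fill}(b). Hence $\mu'$ fills, and $\mu$, $f\mu$, $\mu'$ have the same support. This support is an invariant lamination of $f$. It is filling and uniquely ergodic, so $\nu$, and then $\nu'$, are multiples of $\mu'$.

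(b) Close up $\alpha$ and $\sigma$ with bounded error and apply (a) with a smaller $\eta$. Each intersection point gives an element $g$. Only $O(|\alpha|+|\sigma|)$ elements of $\tQ$ put an endpoint of one segment within distance $r$ of the other, and we discard them.
\end{proof}

\section{A tower of branched covers}

\subsection{Graphs and sections}
The group $G$ acts on $\tM=P\times\R$, shifting the height so as to preserve lengths. Let $K_0<G$ consist of the lifts of the powers of $f^3$. The quotient $\tM/K_0$ is the mapping torus of $f^3$. It is a closed hyperbolic manifold by Thurston's theorem \cite{Ot96}.

Put $E_0=\tM\times P$ and $\Pi_0=\{(a,b)\in K_0\times K_0:ab^{-1}\in\Gamma\}$. The \emph{graph} of $g\in\tQ$ is $Z_g=\{(x,\tau,gx)\}\subset E_0$. We have $(a,b)Z_g=Z_{bga^{-1}}$, so $\Pi_0$ preserves the types. The graphs of types $1,\dots,4$ are pairwise disjoint, and so are the graphs of type $5$. By \ref{maps} a graph of type $5$ meets another graph only over a line $\{\text{vertex}\}\times\R$, with local index $-3$.

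We will construct spaces $E_5\to\dots\to E_1\to E_0$ and groups $\Pi_j$ acting freely on $E_j$. The quotient $E_j/\Pi_j$ will be a bundle with closed surface fibers over $\tM/K_j$, where $K_j$ has finite index in $K_0$, and $E_j$ will be its universal cover. We write
$$1\to N_j\to\Pi_j\to K_j\to1 .$$
A \emph{section} of $E_j$, $j\le4$, is a continuous lift $\tM\to E_j$ of a graph.

The step from $E_{j-1}$ to $E_j$ is as follows. We \emph{select} a family of sections of type $j$ in $E_{j-1}$ which is invariant under a finite index subgroup of $\Pi_{j-1}$ and satisfies
\begin{equation}\label{one}
\text{selected sections over the same graph lie in one $N_{j-1}$-orbit.}
\end{equation}
By \eqref{one} the selected sections are disjoint. We make them orbifold loci of order $3$, and $E_j$ is the universal cover of this orbifold.

The orbifold fundamental group is an extension of a surface-by-cyclic group by a cocompact Fuchsian group. The Fuchsian group has a torsion-free characteristic subgroup of finite index. The quotient by this subgroup is virtually torsion-free, because a finite-by-surface group is virtually a surface group. So the orbifold group has a torsion-free subgroup of finite index, which we take as $\Pi_j$.

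For $j\le4$ the preimage in $E_j$ of every graph is a union of sections. This is clear for types $1,\dots,4$. In a section of type $5$, a small loop around an intersection line links the selected section $-3$ times. So all its lifts are closed, and the section lifts. This is the only reason for the order $3$.

Paths in $E_j$ are measured by their projections to $E_0$. At a constant height the length in $E_0$ is the sum of the lengths in the two copies of $P$.

\subsection{Rectangles and strips}
The complement of a section is homotopy equivalent to a circle. A loop \emph{links} the section if their linking number is not divisible by $3$. We allow the loop to pass through the section while running inside a section of type $5$ over another graph, at a point of index $-3$. We then push it off inside the latter section; the linking number is well defined modulo $3$. A loop in $E_j$ links a graph if its projection to $E_0$ does. We will use two facts.
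\begin{itemize}
\item[(L1)] If a loop in $E_{j-1}$ links a graph of type $j$, then it links a section over this graph. Indeed the linking numbers with these sections add up to the linking number with the graph.
\item[(L2)] The projection to $E_{j-1}$ of a loop in $E_j$ links no selected section, since it is trivial in the orbifold group.
\end{itemize}

Put $\kappa=4\lambda$. A \emph{rectangle} is a $\kappa$-Lipschitz map $[0,T]\times[0,w]\to E_j$ at a constant height.

Let $\gamma\in\Gamma$ be primitive. Let $x(t)$ be the lift of its geodesic representative to an axis, parametrized by length at some height $\tau$. Let $g\in\tQ$ and $h=g\gamma g^{-1}$. The elements $g'\in\tQ$ with $g'\gamma g'^{-1}=h$ are the \emph{strands} of $h$. For a strand $g'$ the element $g^{-1}g'$ commutes with $\gamma$, so it has trivial derivative and its fourth power is a power of $\gamma$. Thus $g'x(t)=gx(t+w)$, where the \emph{position} $w$ lies in $\frac14|\gamma|\Z$ and determines $g'$. Either all strands of $h$ have type $5$ or none has. Positions of strands of the same type differ by multiples of $|\gamma|$.

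Let $g,g'$ be strands whose positions differ by $w>0$. A \emph{strip of width $w$} is a $\kappa$-Lipschitz map $\Psi:\R\times[0,w]\to E_j$ such that $\Psi(t,\cdot)$ lies in the fiber over $(x(t),\tau)$, and the two boundary lines lie in sections over $Z_g$ and $Z_{g'}$. For $j=5$ the last condition refers to the projection to $E_4$.

A graph $Z_{g''}$ \emph{crosses} the strip if the line $g''x(\R)$ crosses the line $gx(\R)$ and the boundary of $\Psi|_{[-T,T]\times[0,w]}$ links $Z_{g''}$ for all large $T$. The element $(\gamma,h)\in\Pi_0$ permutes such graphs, and we count them by its orbits.

\subsection{The choice of sections}

\begin{prop}\label{tower}
For every $\eps_0>0$ the tower can be constructed so that, for some $L$, the following holds in $E_5$.

{\rm(R)} If $T,w\ge L$, the boundary of a rectangle of size $T\times w$ links at most $\eps_0Tw$ graphs.

{\rm(S)} A strip of width $w$ is crossed by at most $\eps_0w|\gamma|$ orbits of graphs.
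\end{prop}

\begin{proof}
At the step $j$ we find $L_j$ and a selection such that:
\begin{itemize}
\item[(R$_j$)] a loop in $E_j$ of constant height and of length at most $8\kappa L_j$ links or meets at most $\eps_0L_j^2/5$ graphs of type $j$;
\item[(S$_j$)] no strip in $E_j$ of width less than $L_j$ is crossed by a graph of type $j$.
\end{itemize}
This suffices. A rectangle with sides at least $L_j$ is a union of at most $Tw/L_j^2$ rectangles with sides in $[L_j,2L_j]$. So its boundary links at most $\eps_0Tw/5$ graphs of type $j$. This gives (R). Letting $T\to\infty$ and using (S$_j$) gives (S).

The group $G$ is virtually special \cite{Ag13}, so it embeds in some $GL_m(\Z)$ \cite{HW08}. The entries of a matrix grow at most exponentially with its word length. Hence a non-trivial element conjugate to a word of length $l$ is non-trivial modulo $3^{n}$ for some $n=O(l)$.

From now on the implied constants may depend on $E_{j-1}$ and $\eps_0$, but not on $L=L_j$. Put $n=C_1L$, where $C_1$ is a large constant. Label the finitely many $N_{j-1}$-orbits of sections of type $j$ by $1,\dots,d$. To each class modulo $3^n$ of elements of type $j$ assign a label, uniformly and independently. Select a section over $Z_g$ if its label is the one assigned to $g$. Then \eqref{one} holds. The selection is invariant under the subgroup $\Pi'<\Pi_{j-1}$ of the elements which preserve the labels and whose image in $\Pi_0$ is trivial modulo $3^n$. Its index is $e^{O(L)}$.

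Consider (R$_j$). Map a Cayley graph of $\Pi_{j-1}$ equivariantly to $E_{j-1}$, missing the sections. A loop of length at most $8\kappa L$ is homotopic to an edge loop of length $O(L)$, by a homotopy which meets $O(L)$ sections and whose projection meets $O(L)$ graphs. Suppose that (R$_j$) fails. By (L1) and (L2) there is then an edge loop of length $O(L)$ which links sections over at least $\eps_0L^2/10$ graphs, while only $O(L)$ of the sections linked by it are selected.

These graphs meet a ball of radius $O(L)$. So for two of them the element $g'g^{-1}$ is conjugate in $G$ to a word of length $O(L)$, and they are distinct modulo $3^n$ if $C_1$ is large. Choose one linked section over each. These sections are selected independently with probability $1/d$. So for a given edge loop the probability of failure is at most $e^{-\delta L^2}$ for some $\delta>0$. There are $e^{O(L)}$ edge loops up to $\Pi'$.

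Consider (S$_j$). The boundary of a strip in $E_{j-1}$ of width less than $L$ lies in two sections at distance at most $\kappa L$. There are $e^{O(L)}$ such pairs up to $\Pi'$. The pair determines $\gamma$ and $h$ up to inversion, and $|\gamma|\le4L$. It also determines the linking numbers of the long boundary loops with the sections over a crossing graph, because these sections move away from the strip as $t\to\pm\infty$.

Let $Z_g$ be a crossing graph of type $j$, and put $b=g\gamma g^{-1}$. Its orbit consists of the graphs of $h^sg\gamma^{-s}=h^sb^{-s}g$, $s\in\Z$. Let $e$ be the order of $GL_m(\Z/3)$. The axes of $h$ and $b$ cross, so $h^eb^{-e}$ is non-trivial and is conjugate to a word of length $O(L)$. The $3$-adic logarithm is an isometry on the matrices congruent to $1$ modulo $3$. Hence $h^{es}\equiv b^{es}$ modulo $3^n$ implies that $s$ is divisible by $3^{n-O(L)}$, where this constant does not depend on $C_1$. So for large $C_1$ the orbit contains $L^2$ graphs distinct modulo $3^n$. By (L1) each of them has a linked section. By (L2) the strip can come from $E_j$ only if none of these sections is selected. This has probability $(1-1/d)^{L^2}$.

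For large $L$ the sum of all these probabilities is less than $1$.
\end{proof}

\section{Folds}

\subsection{Moving geodesics}\label{moving}
Fix $j$. The fiber $Y_x=Y^j_x$ of $E_j$ over $(x,\tau)$ does not depend on $\tau$. It is a branched cover of $P$, and so it is a singular flat CAT(0) plane. Its singular points lie over the vertices and over the points $gx$, $g\in\tQ$. The number of singular points in a unit ball is bounded uniformly in $x$ and $\tau$.

A $u$-leaf of $P$ contains at most one point $gx$ with $g$ of type at most $4$, and at most one with $g$ of type $5$. Indeed, otherwise a translation without fixed points would preserve a leaf of irrational slope.

Let $c\in N_j$ be non-trivial. Denote by $U_c(x)$ and $V_c(x)$ the $u$-length and the $v$-length of its flat geodesic in $Y_x/N_j$. A \emph{base geodesic} is a flat geodesic $x(t)$ in $P$ whose segments have rational directions. Let $c_t\subset Y_{x(t)}$ be the axis of $c$; if there is a band of axes we take the middle one.

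On a compact interval of time the length of $c_t$ is bounded, so only finitely many chains of singular points occur. The condition that a given chain is a geodesic is piecewise semialgebraic in $t$. Thus outside a discrete set of \emph{critical times} $c_t$ is a fixed chain of moving segments, none of them contained in a leaf, and $x(t)$ is not a vertex. It depends continuously on $t$ at all times.

We can follow a point of $c_t$ by dividing the segments in a constant ratio; on a band we move it with the middle axis. We call this a \emph{transported point}. If $x(t)$ has unit speed, then the projection to $P$ of a transported point has speed at most $\lambda$.

At a non-critical time a \emph{$u$-fold} is a point where the projection of $c_t$ to $T_u$ turns back. It is a branch point, lying over some $gx(t)$. We define $v$-folds similarly. Folds are counted modulo $\langle c\rangle$.

An arc of $c_t$ without folds projects to a geodesic of $P$. So if such an arc joins two transported points, its length changes at a rate at most $2\lambda$. Consequently a moving arc without folds, parametrized by length from a transported point, gives a $\kappa$-Lipschitz map to $E_j$.

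A fold \emph{survives} a critical time if it continues through it as a fold of the same kind, continuously on $c_t$ and over the same graph. The maximal paths so obtained are the \emph{trajectories} of folds.

\subsection{Convexity}

\begin{prop}\label{convex}
Parametrize a base geodesic by $u$-length. Then $U_c(x(t))$ is convex and piecewise affine. The absolute value of its slope is at most $2\lambda$ times the number of $u$-folds. The number of trajectories of $u$-folds which begin or end at a time $t_0$ is at most three times the jump of the slope at $t_0$. The same holds for $v$.
\end{prop}

\begin{proof}
The image $z_g(t)\in T_u$ of $gx(t)$ moves along a geodesic with speed $1$ or $\lambda$. If there are no $u$-folds, $U_c$ is the translation length in $T_u$ of the image of $c$ in $\Gamma$. Otherwise it is the sum of the distances between the images of consecutive $u$-folds. This gives the assertions between critical times.

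Let $t_0$ be critical. Cut each segment of $c_{t_0}$ not contained in a leaf at the same small $u$-distance from both its ends. A \emph{block} is one of the resulting pieces which contains a singular point. It consists of two short arcs and a middle part lying over one point $y\in T_u$. For $t$ near $t_0$ cut $c_t$ at the nearby points with the same images in $T_u$. Outside the blocks there are no $u$-folds and the $u$-length is constant.

Fix a block. Let $l(t)$ be its $u$-length and let $y^\pm\in T_u$ be the images of its ends. For $t\ne t_0$ its folds lie on a star centered at $y$, at distances $|t-t_0|$ or $\lambda|t-t_0|$ from $y$. In a tree with edges of length at least $\delta$, a path which turns back $m$ times exceeds the distance between its ends by at least $m\delta$.

Suppose that $y^-\ne y^+$. Then $l(t_0)=d(y^-,y^+)$. So $l(t)\ge l(t_0)+m|t-t_0|$, where $m$ is the number of $u$-folds in the block at the time $t$. The jump of the slope of $l$ is at least the total number of these folds before and after $t_0$.

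Suppose that $y^-=y^+$. The ends of the block lie on the same $u$-leaf of $P$ and on different $u$-leaves of $Y^j$. Let $i$ be the least index such that they lie on different leaves of $Y^i$. In $Y^{i-1}$ close up the image of the block by a segment of a leaf. For $t$ near $t_0$ this loop does not lift to a loop in $Y^i$. So it meets or surrounds a selected point of type $i$, and therefore it meets the $u$-leaf of that point. The loop lies in a thin neighborhood of the middle part, so at the time $t_0$ this point lies over the leaf $y$. Only one graph $Z_g$ of type $i$ has this property. Thus the image of the block contains $z_g(t)$ for all $t$ near $t_0$, and
$$l(t)\ge2d(y^+,z_g(t))+(m-1)|t-t_0|,\qquad l(t_0)=2d(y^+,z_g(t_0)).$$
The first term on the right is convex, and its slope is $\pm2$ or $\pm2\lambda$. So the jump of the slope of $l$ is non-negative. It is at least a third of the total number of folds before and after $t_0$, unless $m=1$ on both sides and $d(y^+,z_g(t))$ is affine.

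We show that in this last case the fold survives. Otherwise its limits from the two sides are distinct points of the middle part, both lying over $gx(t_0)$. The path between them turns back inside the leaf at a branch point over another point $g'x(t_0)$. Both angles there are at least $2\pi$, so $c_t$ passes through this branch point for all nearby $t$. Hence $z_{g'}(t)\in[y^+,z_g(t)]$ on both sides of $t_0$. This is impossible, since $z_g$ and $z_{g'}$ coincide at $t_0$ and have different speeds. Summing over the blocks proves the Proposition.
\end{proof}

\section{Convex cocompactness}

\subsection{Curves with few folds}
We first fix the constants.

Let $\gamma$ and $h$ be as in the definition of a strip, at the height where $u(\gamma)=v(\gamma)$. The elements $g''\in\tQ$ for which $g''x(\R)$ crosses $gx(\R)$ form $\sum_{q\in Q}\iota(q\gamma,h)$ double cosets $\langle h\rangle g''\langle\gamma\rangle$. Call such a coset \emph{bad} if $g''x(t)=g'x(t)$ for some $t$ and some strand $g'$ of $h$ of type at most $4$. Otherwise call it \emph{good}.

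In a bad coset $g''$ has type $5$ and $x(t)$ is a vertex, and these data with $g'$ determine $g''$. So there are $O(|\gamma|)$ bad cosets. By \ref{count}(a) the total number of cosets is at least a constant times $|\gamma|^2$. There is always a good coset. Indeed, if all were bad, then $\gamma$ would be simple and, by \ref{fill}(a), a core; but a core contains no vertices. Hence there exists $\eps_1>0$ such that
\begin{equation}\label{good}
\text{the number of good cosets is at least }\eps_1|\gamma|^2 .
\end{equation}

\medskip
\noindent\textbf{Convention.} Let $\eps$ be given by \ref{count} for $\eta=1/40$. We fix $\eps_0<\min(\eps/2,\eps_1/4)$ and a tower satisfying \ref{tower}. We put $K=K_5$ and $M=\tM/K$, denote by $S$ the fiber of $E_5/\Pi_5\to M$, and denote by $\Phi:K\to\Mod(S)$ the monodromy.
\medskip

We say that $c\in N_5\setminus\{1\}$ is \emph{$\ell$-balanced} at $(x,\tau)$ if $U_c(x)$ and $V_c(x)$, measured at the height $\tau$, both lie in $[\ell,4\ell]$.

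\begin{prop}\label{few}
There exist $T_0,\delta_0>0$ with the following property. If $c$ is $\ell$-balanced at the initial point of a base geodesic $\alpha$ of length $T_0$, then it has at least $\delta_0\ell$ trajectories of folds along $\alpha$.
\end{prop}

\begin{proof}
Put $\Lambda=C_2T_0$, where first $C_2$ and then $T_0\ge L$ are chosen large. By symmetry assume $u(\alpha)\ge T_0/2$. Replacing $c$ by a power, we may assume that $\ell$ is much greater than $\Lambda$. Cut a period of $c_0$ into arcs of length $\Lambda$ and a remainder. At least a fifth of its length is $v$-length. So at least $\ell/(6\Lambda)$ of the arcs have $v$-length at least $\Lambda/10$.

Transport the midpoint of each of these arcs, and let $J(t)\subset c_t$ be the arc of radius $\Lambda/2-3\lambda t$ around it. As long as such arcs have contained no folds, they stay disjoint and no fold can enter them from outside, by \ref{moving}. So the first fold in any of them appears at the beginning of a trajectory, and different arcs give different trajectories. Suppose that there are fewer than $\ell/(6\Lambda)$ trajectories. Then one of the arcs never contains a fold.

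We obtain a rectangle of size $T_0\times w$, where $w=\Lambda-6\lambda T_0$. Its sides at the times $0$ and $T_0$ project to geodesics $\sigma,\sigma'\subset P$ whose corresponding endpoints are at most $\kappa T_0$ apart. We have $v(\sigma)\ge w/20$, so $\alpha$ and $\sigma$ are $1/40$-transverse. By hyperbolicity $\sigma'$ stays within a uniform distance $r$ of $\sigma$, except within $2\kappa T_0$ of the ends.

Take the $\eps T_0w$ elements $g$ given by \ref{count}(b). Discard those for which $g\alpha$ comes within $3\kappa T_0$ of an end of $\sigma$. Their number is $O(T_0^2)$, with a constant independent of $C_2$. So at least $\eps T_0w/2$ elements remain. In the complement of their graphs, the projection to $E_0$ of the boundary of our rectangle is homotopic to the boundary of $\alpha\times\sigma$. The latter has linking number $\pm1$ with each of them. This contradicts (R).
\end{proof}

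\subsection{Periodic curves}
Let $\gamma\in\Gamma$ be primitive with axis $x(t)$. Call $c\in N_j\setminus\{1\}$ \emph{bounded} if its length is bounded along this axis. By \ref{convex} the functions $U_c$ and $V_c$ are then constant, and all trajectories of folds are defined for all $t$.

Consecutive folds of a bounded element stay at a bounded distance from each other. So all its folds lie over strands of a single element $h$. The next Proposition shows that a bounded element cannot be confined to a part of one period of $h$. It is the reason for condition \eqref{one} and for treating the five types in separate steps.

\begin{prop}\label{range}
Let $c\in N_j$ be bounded and have trivial image in $\Gamma$. Then there exist distinct $g_1,g_2\in\tQ$ of the same type such that for all $t$ the image of $c_t$ in $T_u$ contains $z_{g_1}(t)$ and $z_{g_2}(t)$.
\end{prop}

\begin{proof}
We use induction on $j$. For $j=0$ there is no such $c$. Let $T'(t)$ be the tree of $u$-leaves of $Y^{j-1}_{x(t)}$. If the image of $c$ in $N_{j-1}$ is non-trivial, it is bounded and its axis in $T'(t)$ lies in the image of $c_t$. Then the induction hypothesis applies.

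Otherwise, at a non-critical time, the image of $c_t$ in $T'(t)$ is a finite tree with at least two endpoints. The geodesic $c_t$ can turn back in $T'(t)$ only over a selected section of $E_{j-1}$. So it has folds over two distinct selected sections $Z_1,Z_2$. The selected sections are disjoint and locally finite, so these folds stay over $Z_1$ and $Z_2$ for all $t$. If $Z_1$ and $Z_2$ lie over different graphs, we are done.

If not, then by \eqref{one} we have $Z_2=c'Z_1$, where $c'\in N_{j-1}$ is non-trivial and has trivial image in $\Gamma$. The two sections stay at a bounded distance along the axis, so $c'$ is bounded. Its axis in $T'(t)$ is covered by the $\langle c'\rangle$-translates of the segment between the images of $Z_1$ and $Z_2$. So its image in $T_u$ lies in that of $c_t$, and the induction hypothesis applies to $c'$.
\end{proof}

\begin{prop}\label{nobounded}
There are no bounded elements in $N_5$.
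\end{prop}

\begin{proof}
Let $c$ be bounded. At a suitable height $U_c=V_c$, so $c$ has folds by \ref{few}. They lie over strands of some $h$. From now on we use the height at which $u(\gamma)=v(\gamma)$.

The positions of the folds span an interval of length at least $|\gamma|$. If the image of $c$ in $\Gamma$ is non-trivial, it maps the strand of a fold to another such strand of the same type, and this is clear. Otherwise the image of $c_t$ in $T_u$ is the segment spanned by the $u$-folds. The elements $g_1,g_2$ of \ref{range} follow this segment along the axis of $h$, so they are strands of $h$. They have the same type, and their positions lie between those of folds.

The arc of $c_t$ between two consecutive folds projects to a geodesic of $P$. Its length is the distance between the two strands, which is constant. Each fold projects into one section of $E_4$, because the sections over a graph of type at most $4$ are disjoint, and so are the selected sections of type $5$. Hence every such arc of positive length sweeps out a strip. Choose finitely many of these strips whose intervals of positions cover an interval $I$ of length $W\ge|\gamma|$ with multiplicity at most two. By (S) they are crossed by at most $2\eps_0W|\gamma|$ orbits of graphs in total.

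Let $g''$ belong to a good coset. We claim that there is a gap between two adjacent positions of strands such that $Z_{g''}$ crosses every strip whose interval contains this gap. The lines $g''x(\R)$ and $gx(\R)$ meet in a compact segment. So the numbers $s$ for which $g''x(t)=gx(t+s)$ for some $t$ form a compact interval $I''$. The linking number of a strip depends only on its two strands and is additive. It equals $\pm1$ if the strands lie on opposite sides of $I''$, and $0$ if they lie on the same side. This proves the claim if $I''$ contains no position of a strand.

Suppose that $I''$ contains the position of a strand $g'$. Since the coset is good, $g'$ has type $5$. By \ref{maps} the element $g'^{-1}g''$ fixes a vertex of the axis and its separatrices. It moves each of the two edges of the axis at this vertex to another direction in the same quadrant. So the two lines have only one common point, and $I''$ is a point. The linking numbers for the two gaps adjacent to it add up to $\pm1$ modulo $3$. One of them is therefore non-zero, and that gap has the required property. The claim is proved.

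Replacing $g''$ by $hg''$ shifts the gap by $|\gamma|$. So each good coset gives at least $\lfloor W/|\gamma|\rfloor\ge W/(2|\gamma|)$ orbits whose gaps lie in $I$. By \eqref{good} our strips are crossed by at least $\eps_1W|\gamma|/2$ orbits. This contradicts the choice of $\eps_0$.
\end{proof}

\begin{prop}\label{pA}
For every $a\in K\setminus\{1\}$ the class $\Phi(a)$ is pseudo-Anosov.
\end{prop}

\begin{proof}
Let $a\in\Gamma$. If $\Phi(a)$ is not pseudo-Anosov, then a power of it fixes the conjugacy class of some $c\in N_5\setminus\{1\}$. This element is bounded along the axis of $a$, contrary to \ref{nobounded}.

Let $a\notin\Gamma$. Its monodromy on the fiber of $E_0/\Pi_0$ is a non-trivial power of $f$. Suppose that it is pseudo-Anosov at the step $j-1$. Consider the closed fiber on which the selected sections define marked points. The monodromy is pseudo-Anosov on this surface when the marked points are ignored. If it is reducible relative to them, then a reducing curve bounds a disc with at least two marked points.

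In that case a lift $\hat a\in\Pi_{j-1}$ of a power $a^s$ preserves two distinct selected sections. They lie over graphs $Z_g$ and $Z_{bg}$, where $b\in\Gamma$ commutes with $ga^sg^{-1}$. So $b=1$. By \eqref{one} the two sections differ by a non-trivial element of $N_{j-1}$. This element commutes with $\hat a$, which is impossible.

Thus the monodromy is pseudo-Anosov on the marked surface. The next fiber covers it with branching of order $3$ at every point over a marked point. So the lifted map is pseudo-Anosov on the closed fiber at the step $j$.
\end{proof}

\subsection{Absence of distortion}
The following statement is a form of the flaring condition of Bestvina and Feighn \cite{BF92}.

\begin{prop}\label{flare}
There exists $R$ such that, at any height and for any $\ell$, no element is $\ell$-balanced at all points of a base geodesic of length $R$.
\end{prop}

\begin{proof}
Suppose that $c$ is $\ell$-balanced along a base geodesic of length $R$. At each time it has $O(\ell)$ singular points, and so $O(\ell)$ folds. By \ref{convex} only $O(\ell)$ trajectories begin or end inside the whole geodesic. Fix a large $T\ge T_0$. If $R$ is large, there is a subsegment $\alpha$ of length $T$, with non-critical endpoints, inside which at most $\delta_0\ell/10$ trajectories begin or end.

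By \ref{few} at least $\delta_0\ell/4$ pairs of consecutive folds of one kind remain folds along all of $\alpha$. The arcs between the folds of these pairs do not overlap. At each endpoint of $\alpha$ their total length is at most $8\ell$. So one of them has length at most $C_3=64/\delta_0$ at both endpoints. Consecutive folds of one kind have different images in the corresponding tree. Hence the two folds lie over distinct graphs $Z_g,Z_{g'}$, and $b=g^{-1}g'\ne1$ moves both endpoints of $\alpha$ by at most $\lambda C_3$.

If the derivative of $b$ is $A^{\pm1}$, then $b$ multiplies the distances in $T_u$ and $T_v$ by $\lambda^{\pm1}$ and $\lambda^{\mp1}$. This bounds $u(\alpha)$ and $v(\alpha)$, and is impossible for large $T$. So $b$ is a translation without fixed points. Its displacement is bounded, and $\alpha$ lies within a bounded distance of its axis.

A bounded power $a$ of $b$ lies in $K$, in one of finitely many conjugacy classes. By \ref{pA} the class $\Phi(a)$ is pseudo-Anosov. So the greater of the lengths of $\Phi(a)^{\pm s}c$, divided by the length of $c$, tends to infinity with $s$ uniformly in $c$. Apply this at the middle of $\alpha$. For large $T$ it contradicts the fact that the length of $c$ stays in $[2\ell,8\ell]$ along $\alpha$.
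\end{proof}

\begin{prop}\label{undist}
The homomorphism $\Phi$ is a quasi-isometric embedding.
\end{prop}

\begin{proof}
Fix a vertex $x_0\in P$. Fix $c\in N_5$ whose image in $\Gamma$ has non-zero holonomy. At the height $0$ both $U_c$ and $V_c$ are bounded below by a positive constant on all of $P$.

Let $a\in K$ and $a(x_0,0)=(x_1,\tau_1)$. Let $m$ be the word length of $\Phi(a)$ in $\Mod(S)$ plus one. The length of $c$ over $(x_1,\tau_1)$ equals that of $\Phi(a)^{-1}c$ over $(x_0,0)$, so it is $e^{O(m)}$. Hence $|\tau_1|=O(m)$, and at the height $0$ the numbers $U_c(x_1)$ and $V_c(x_1)$ are $e^{O(m)}$.

The flat geodesic $[x_0,x_1]$ is a base geodesic. By \ref{convex} the functions $\log U_c$ and $\log V_c$ have total variation $O(m)$ along it. Cut it into $O(m)$ pieces on each of which $U_c$ and $V_c$ change by a factor at most $2$. Place each piece in $\tM$ at the height where $U_c=V_c$ at its initial point. By \ref{flare} it has length less than $R$ there. Consecutive heights differ by at most $\log2$, and all the heights are $O(m)$. So the distance in $\tM$ from $(x_0,0)$ to $(x_1,\tau_1)$ is $O(m)$. The group $K$ acts on $\tM$ properly and cocompactly, so the word length of $a$ is $O(m)$.
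\end{proof}

\begin{proof}[Proof of Theorem A]
The manifold $M$ is a finite cover of the mapping torus of $f^3$. So it is closed and hyperbolic, and it fibers over the circle. By \ref{pA} the homomorphism $\Phi$ is injective and its image is purely pseudo-Anosov. By \ref{undist} the image is undistorted. It is convex cocompact by the Criterion.
\end{proof}

\section{Degenerate surface groups}

\subsection{Proof of Theorem B}
The fundamental group of the $S$-bundle over $M$ is the extension $\Pi_5$ associated with a convex cocompact group. So it is hyperbolic \cite{Ha05}, \cite{MS12}. The bundle fibers over the circle because $M$ does. This proves $\mathsf a$.

The group $H=\pi_1B$ is infinite, normal and of infinite index in the hyperbolic group $K$. So it is not quasiconvex in $K$, and hence it is distorted in $K$ and in $\Mod(S)$. By the Criterion it is not convex cocompact. It is purely pseudo-Anosov by \ref{pA}. By \cite[Theorem 1.1]{FM02} the limit set of $K$ is an equivariantly embedded copy of $\partial K=\mathbb S^2$, and the normal subgroup $H$ has the same limit set. This proves $\mathsf b$.

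The fundamental group of the $S$-bundle over $B$ is the extension associated with $H$. It is not hyperbolic, by \cite{FM02} and $\mathsf b$, and it is a subgroup of $\Pi_5$. This proves $\mathsf c$. \qed

\subsection{Questions}
Our construction gives one commensurability class of manifolds, and the genus of $S$ is very large. It leaves the following questions open.

1) Is every closed hyperbolic $3$-manifold group virtually a convex cocompact subgroup of a mapping class group? In which genera do such subgroups occur?

2) Are there convex cocompact subgroups of cohomological dimension at least four?

3) Is there a singly degenerate counterpart of $H$ which acts cocompactly on its domain of discontinuity? This is a case of \cite[Question 1]{KL08a}, the analog in $\Mod(S)$ of the first question of \cite{GP11}.

\end{document}
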